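\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Lb}{\bar L}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Cp}{\mathcal C^+}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\Rre}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}

\begin{document}

\title[Irregularity of the Complex Green Operator]{Global Irregularity of the Szeg\H o Projection and the Complex Green Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Szeg\H o projection and the complex Green operator of a Diederich--Forn\ae ss worm do not preserve $C^\infty$. The same holds on every smooth, bounded, pseudoconvex domain in $\C^2$ whose boundary contains an isolated complex annulus, with nonzero winding, across which the Levi form vanishes to exactly second order. No symmetry is assumed, and the result holds for every smooth boundary measure and for every smoothly weighted Bergman projection. Examples in all dimensions follow. A weighted microlocal estimate reduces the problem to a family of operators on a strip.
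\end{abstract}

\maketitle

\section{Introduction and Results}

In this article, we show that the Szeg\H o projection and the complex Green operator of a smooth, bounded, pseudoconvex domain can fail to preserve $C^\infty$. The obstruction is a complex annulus in the boundary. We first use microlocal weights to prove an a priori Sobolev estimate outside a discrete set of indices. We then show by scaling that these estimates are incompatible with global regularity.

Let $\Omega\subset\C^n$ be smooth, bounded, and pseudoconvex, and let $M=b\Omega$. The operator $\dbar_b$ has closed range \cite{Sha85,BoSh86,Koh86}, so the Kohn Laplacian $\Box_b$ on $(0,q)$-forms has a bounded inverse modulo its kernel. This is the complex Green operator $G_q$. It determines the Szeg\H o projection $S$ through
\begin{equation}\label{eq:SG}
S=I-\Box_bG_0=I-\dbar_b^*G_1\dbar_b .
\end{equation}
An operator is \emph{globally regular} if it preserves $C^\infty$. Several conditions are known to make $G_q$ globally regular: a plurisubharmonic defining function \cite{BoSt91}, property $(P)$ \cite{RaSt08,Rai10}, and exactness of D'Angelo's form on the null space of the Levi form \cite{StZe15}; see also \cite{KhRa20}. The last condition goes back to the work of Boas and Straube \cite{BoSt93} on the Bergman projection. For a complex annulus in $M$, it says that a winding number vanishes. The survey \cite{BiSt17} describes this theory.

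Negative results have mostly concerned the Bergman projection of the worm domains of \cite{DiFo77a}. Following Kiselman \cite{Kis91}, Barrett \cite{Bar92} proved that this projection is unbounded on high Sobolev spaces; see \cite{Bar98,BaSa12} for related domains. Christ \cite{Chr96} proved that it is not globally regular. Both proofs use the rotational symmetry of the worm. For Szeg\H o projections, there are results on non-smooth model worms \cite{MoPe17} and on $L^p$ irregularity \cite{LaSt21}. To our knowledge, it has remained open whether the Szeg\H o projection or the complex Green operator of the smooth worm is globally regular.

Our goal is to answer this question without using symmetry. We call a closed complex annulus $\Sigma\subset M$ \emph{nondegenerate} if the nearby points of $M\setminus\Sigma$ are strictly pseudoconvex and the Levi form vanishes to exactly second order across $\Sigma$. The precise definition, and that of the winding number, are in Section \ref{sec:def}. Our main result is the following.

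\begin{thm}\label{thm:main}
Let $\Omega=\{r<0\}\subset\C^2$ be a smooth, bounded, pseudoconvex domain whose boundary $M$ contains a nondegenerate annulus with nonzero winding number. Then none of the following operators is globally regular:
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item the Szeg\H o projection for any smooth positive measure on $M$;
\item the complex Green operators $G_0$ and $G_1$ for any smooth Hermitian metric on $M$;
\item the Bergman projection for any weight $(-r)^j\omega_0$, where $j\geq0$ is an integer and $\omega_0\in C^\infty(\bar\Omega)$ is positive.
\end{enumerate}
\end{thm}

Away from the annulus, only pseudoconvexity is assumed. If the annulus is the whole weakly pseudoconvex set and its winding number is zero, then the Euclidean Bergman projection and Green operators are globally regular \cite{BoSt93,StZe15}. Within this class of domains, the sufficient condition of those papers is therefore also necessary. Part (iii) extends Christ's theorem to domains and weights without symmetry. We do not know whether the second order hypothesis can be dropped, or whether the annulus can be replaced by any bordered Riemann surface.

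\begin{cor}\label{cor:worm}
The conclusions of Theorem \ref{thm:main} hold on the Diederich--Forn\ae ss worm domains. For every $n\geq2$, there is a smooth, bounded, pseudoconvex domain in $\C^n$ on which the Euclidean operators $S$, $G_0$, and $G_1$ are not globally regular.
\end{cor}

The overall plan, playing an a priori estimate against a scaling argument, is Christ's, and the scaling argument is modeled on Barrett's. The estimate comes from the method of Raich \cite{Rai10}, which builds on Kohn \cite{Koh86} and Nicoara \cite{Nic06}. On the positive microlocal cone, the Levi form times the frequency and the complex Hessian of a weight enter the energy together, and a large Hessian absorbs all errors of order zero. We also keep the Levi term. If $t$ is a coordinate transverse to $\Sigma$ and $\tau$ is its dual variable, this term bounds $p=t\sqrt\tau$. At high frequency, the problem then splits into problems on a strip, indexed by $p$. Those with $p\neq0$ turn out to be harmless. The one with $p=0$ has resonances for every choice of measure, and they cause the irregularity.

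\section{Definitions and Notation}\label{sec:def}

\subsection{The tangential Cauchy--Riemann operator}
Except in Section \ref{sec:cor}, $\Omega\subset\C^2$. Let $HM$ be the complex tangent bundle of $M$, and set
\[
\Lb=r_{\bar z_2}\p_{\bar z_1}-r_{\bar z_1}\p_{\bar z_2},\qquad d\mu=d\sigma/|\nabla r| .
\]
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(d\mu)$. Since $\Lb$ is divergence free and annihilates $r$, we have $\Lb^*=-L$. Fix a purely imaginary vector field $T$ transverse to $HM$, with its sign chosen so that
\begin{equation}\label{eq:levi}
[L,\Lb]=\lambda T+cL-\bar c\Lb,\qquad\lambda\geq0 .
\end{equation}
The function $\lambda$ is the Levi form. The characteristic set of $\Lb$ splits into $\Char^+$ and $\Char^-$ according to the sign of the symbol of $T$. We use two known facts.

\smallskip\noindent
(F1) The operator $L$ has closed range in $L^2(M)$. If $k\in\mathbb N$ and $h\in H^k(M)$ is orthogonal to the $L^2$ kernel of $\Lb$, then $Lv=h$ has a solution in $H^k(M)$ \cite{BoSh86,Koh86}.

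\smallskip\noindent
(F2) A distribution $g$ with $\Lb g=0$ is the boundary value of a holomorphic function, and its wave front set lies in $\Char^+$. By the closed graph theorem, if the microsupport of a pseudodifferential operator $B$ misses $\Char^+$, then $B$ maps $H^s\cap\ker\Lb$ continuously to $C^\infty(M)$ for every $s$.

\subsection{Annuli}
\begin{defn}
Let $\Sigma\subset M$ be a smoothly embedded compact annulus with $T\Sigma=HM|_\Sigma$. We call $\Sigma$ \textbf{nondegenerate} if
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\lambda>0$ on $U\setminus\Sigma$ for some neighborhood $U$ of $\Sigma$, and
\item at every point of $\Sigma$, the second derivative of $\lambda$ in a direction transverse to $\Sigma$ is positive.
\end{enumerate}
\end{defn}
The \textbf{winding number} is $1/2\pi$ times the period, around $\Sigma$, of D'Angelo's form $-\mathrm{Lie}_V\vartheta$. Here $\vartheta$ is a real $1$-form with kernel $HM$, and $V$ is a real vector field with $\vartheta(V)=1$. The form is closed on $\Sigma$, and the period is independent of these choices \cite{BoSt93}. We assume from now on that it is not zero.

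\subsection{Projections}
Let $A$ be a classical pseudodifferential operator on $M$ of order $a\leq0$, with positive principal symbol, such that $(Au,v)$ is an inner product equivalent to that of $H^{a/2}(M)$. Let $S_A$ be the orthogonal projection onto $H^{a/2}\cap\ker\Lb$ for this inner product. We will deduce Theorem \ref{thm:main} from the following statement.

\begin{thm}\label{thm:A}
Under the hypotheses of Theorem \ref{thm:main}, $S_A$ does not preserve $C^\infty(M)$.
\end{thm}

\section{Computations in Local Coordinates}

\subsection{Coordinates near the annulus}
Uniformize $\Sigma$ as $\{x+iy:x\in\R/2\pi\mathbb Z,\ 0\leq y\leq\ell\}$. After shrinking $U$, extend $(x,y)$ to coordinates $(x,y,t)$ on $U$, with $t=0$ on $\Sigma$. Put
\[
U_0=U\cap\{0\leq y\leq\ell\},\quad d=\min(y,\ell-y),\quad \dbar=\tfrac12(\p_x+i\p_y),\quad \p=\tfrac12(\p_x-i\p_y).
\]
We orient $t$ so that we may take $T=D_t=-i\p_t$ on $U$.

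The bundle $HM$ is spanned by $X=\p_x+\alpha_1\p_t$ and $Y=\p_y+\alpha_2\p_t$. On $U_0$ we have $\alpha_j=a_j(x,y)t+O(t^2)$, and so
\[
[X,Y]=\big((\p_xa_2-\p_ya_1)t+O(t^2)\big)\p_t .
\]
Pseudoconvexity forces $a_1dx+a_2dy$ to be closed. After multiplying $t$ by a positive function, this form becomes $\gamma\,dx$, where $\gamma$ is the winding number. Replacing $(x,y)$ by $(-x,\ell-y)$ if necessary, we assume $\gamma>0$. Thus, on $U_0$,
\[
\tfrac12(X+iY)=\dbar+\big(\tfrac\gamma2t+b(x,y)t^2+O(t^3)\big)\p_t .
\]
The commutator $[\frac12(X-iY),\frac12(X+iY)]$ equals $(\lambda_2t^2+O(t^3))D_t$, where
\begin{equation}\label{eq:lam2}
\lambda_2=-2\Imm\big(\p b+\tfrac\gamma2b\big).
\end{equation}
Modulo $HM$, this commutator is a positive multiple of $[L,\Lb]$. Nondegeneracy therefore says that $\lambda_2>0$ on $\Sigma$, and we may assume $\lambda\geq c_0t^2$ on $U_0$.

Write $\Lb=e\Lb_1$, where $e\neq0$ and
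\[
\Lb_1=\tfrac12(X+iY)+h_0(X-iY),\qquad h_0=0\text{ on }\Sigma .
\]
Let $d\mu=J\,dx\,dy\,dt$, and let $-L_1$ be the formal adjoint of $\Lb_1$ for $dx\,dy\,dt$. Then $JLw=L_1(\bar eJw)$. With $X_0=\p_x+\gamma(t\p_t+\frac12)$, we have on $U_0$
\begin{equation}\label{eq:normal}
\begin{aligned}
\Lb_1&=\tfrac12(X_0+i\p_y)-\tfrac\gamma4+b\,t^2\p_t+\mathcal E,\\
L_1&=\tfrac12(X_0-i\p_y)+\tfrac\gamma4+\bar b\,t^2\p_t+\mathcal E'.
\end{aligned}
\end{equation}
Here $\mathcal E$ and $\mathcal E'$ are sums of operators $u\mapsto V(t\,h\,u)$, with $h$ smooth and $V\in\{1,X_0,\p_y,t^2\p_t\}$.

\subsection{Pseudodifferential operators}
Let $\Cp$ be a small conic neighborhood of $\Char^+$. Choose a positive, invertible, elliptic operator $\Lambda$ of order one whose principal symbol equals that of $T$ on $\Cp$, and set $\|u\|_s=\|\Lambda^su\|$. Let $\Psi$ have order zero and microsupport in $\Cp$, and equal the identity microlocally near $\Char^+$. Fix $\chi\in C_c^\infty(U)$ with $\chi=1$ near $\Sigma$.

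Let $\Gamma$ be the part of $\Char^+$ over $\Sigma$. It consists of the covectors $\tau\,dt$ with $\tau>0$. On $\Gamma$, the principal symbols of the order zero operators
\begin{equation}\label{eq:comm}
[\Lambda^s,\Lb]\Lambda^{-s}\quad\text{and}\quad[\Lambda^s,L]\Lambda^{-s}\qquad\text{are}\qquad \tfrac12s\gamma e\quad\text{and}\quad\tfrac12s\gamma\bar e .
\end{equation}
The principal symbol of $JA$ on $\Gamma$ is $\omega(x,y)\tau^a$, for a smooth positive function $\omega$ on $\Sigma$.

\subsection{The variable $p$}
Let $\hat u(x,y,\tau)$ be the unitary Fourier transform in $t$. Choose a smooth $\theta$ with $0\le\theta\le1$, $\theta(\rho)=0$ for $\rho\leq1$, and $\theta(\rho)=1$ for $\rho\geq2$. Define
\[
\F u(x,y,p)=\frac1{\sqrt{2\pi}}\int_0^\infty e^{ip\rho}\,\theta(\rho)\sqrt{\rho/2}\;\hat u(x,y,\rho^2/4)\,d\rho,
\qquad \tilde X=\p_x+\tfrac\gamma2\big(p\p_p+\tfrac12\big).
\]
For fixed $(x,y)$, $\F$ is a contraction on $L^2(\R)$. It is isometric on functions with frequencies in $\{\tau\geq1\}$.

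A sequence $u_k\in C_c^\infty(U)$ is \emph{concentrating} if it is bounded in $L^2$, $tu_k\to0$ in $L^2$, and $\hat u_k\to0$ in $L^2(\{\tau<R\})$ for every $R$. A sequence on $\Sigma\times\R_p$ is \emph{null} if it tends to zero in $L^2(\Sigma\times[-R,R])$ for every $R$. It is \emph{negligible} if it has the form $\tilde Xe_k^1+\p_ye_k^2+e_k^3$ with each $e_k^i$ null.

\begin{lem}\label{lem:F}
If $u_k$ is concentrating, then, modulo negligible sequences,
\begin{align*}
\F\Lb_1u_k&=\big(\tfrac12(\tilde X+i\p_y)-\tfrac\gamma4+ibp^2\big)\F u_k,\\
\F L_1u_k&=\big(\tfrac12(\tilde X-i\p_y)+\tfrac\gamma4+i\bar bp^2\big)\F u_k .
\end{align*}
Moreover, $\|p\F u\|\leq C(\|t\langle D_t\rangle^{1/2}u\|+\|u\|)$, with $L^2$ norms over $\Sigma\times\R$.
\end{lem}

\begin{proof}
Under the substitution $\hat u\mapsto\sqrt{\rho/2}\,\hat u(\rho^2/4)$, the operators $t\p_t+\frac12$ and $tD_tt$ become
\[
-\tfrac12\big(\rho\p_\rho+\tfrac12\big)\qquad\text{and}\qquad-\p_\rho^2-\tfrac14\rho^{-2}.
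\]
The Fourier transform in $\rho$ turns $i\p_\rho$ into $p$. The term $\theta\rho^{-2}$ and the commutators with $\theta$ contribute null sequences, because $\hat u_k\to0$ on $\{\tau<R\}$. Since $t^2\p_t=i\,tD_tt-t$, the sequences
\[
\F X_0u_k-\tilde X\F u_k\qquad\text{and}\qquad\F(t^2\p_tu_k)-ip^2\F u_k
\]
are null. The same holds for $t\,h\,u_k$, which tends to zero in $L^2$. Hence $\F\mathcal Eu_k$ and $\F\mathcal E'u_k$ are negligible, and \eqref{eq:normal} gives the two formulas. The inequality follows from $\p_\rho=\sqrt\tau\,\p_\tau$.
\end{proof}

\subsection{The model operator}
For $\zeta\in\C$, let $\p_\zeta=\p+\zeta/2$ and $\dbar_\zeta=\dbar+\zeta/2$, and set
\[
H(\zeta)=-\dbar_\zeta\,\omega^{-1}\p_\zeta:H^1_0(\Sigma)\to H^{-1}(\Sigma).
\]
We call $\zeta$ a \textbf{resonance} if $H(\zeta)$ is not invertible. A real number $s$ is \textbf{exceptional} if there is a resonance with $\Rre\zeta=\gamma(s-a/2)$. By Lemma \ref{lem:res}, the exceptional numbers form a closed discrete set that is unbounded above. Throughout, $\delta=(a-1)\gamma/2$.

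\section{The Basic Estimate}

This section is devoted to the following a priori estimate.

\begin{prop}\label{prop:basic}
Suppose $s>0$ is not exceptional. There is a constant $C$ such that
\[
\|\chi S_Af\|_s\leq C\|f\|_s
\]
whenever $f$ and $S_Af$ are both smooth.
\end{prop}

\subsection{The weighted estimate}
The first lemma is the three-dimensional form of the estimate on the positive cone in \cite{Koh86,Nic06,Rai10}, with the Levi term retained.

\begin{lem}\label{lem:weight}
Let $B$ have order zero and microsupport in $\Cp$, and let $\sigma\geq0$. If $v\in L^2(M)$ and $u=Bv$ is smooth, then
\[
\|u\|_\sigma+\|\Lb u\|_\sigma+\|\sqrt\lambda\,\Lambda^{\sigma+1/2}u\|\leq C\big(\|Lu\|_\sigma+\|v\|\big).
\]
\end{lem}

\begin{proof}
Let $\phi=N|z|^2$, $P=e^{\phi/2}Le^{-\phi/2}$, and $u'=e^{\phi/2}\Lambda^\sigma u$. Constants without a subscript $N$ are independent of $N$. By \eqref{eq:levi},
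\[
[P^*,P]=\lambda T+cP+\bar cP^*+\Rre(L\Lb\phi+cL\phi).
\]
Using $\Lb z_j=0$ and \eqref{eq:levi}, the last term equals $N(|Lz_1|^2+|Lz_2|^2+O(\lambda))$. It is therefore at least $c_0N-CN\lambda$. On $\Cp$, the operator $T-\Lambda$ has order zero, so
\[
\Rre(\lambda Tu',u')\geq\|\sqrt\lambda\Lambda^{1/2}u'\|^2-C\|u'\|^2-C_N\|v\|^2 .
\]
Writing $(\lambda u',u')=(\lambda\Lambda^{1/2}u',\Lambda^{-1/2}u')+O(\|u'\|_{-1/2}^2)$ gives
\[
CN(\lambda u',u')\leq\tfrac12\|\sqrt\lambda\Lambda^{1/2}u'\|^2+C_N\|u'\|^2_{-1/2}.
\]
Insert these bounds in $\|Pu'\|^2=\|P^*u'\|^2+([P^*,P]u',u')$. We obtain
\[
(c_0N-C)\|u'\|^2+\tfrac12\|P^*u'\|^2+\tfrac12\|\sqrt\lambda\Lambda^{1/2}u'\|^2
\leq2\|Pu'\|^2+C_N\big(\|u'\|_{-1/2}^2+\|v\|^2\big).
\]
Conjugation by $e^{\phi/2}$ changes the order zero operator $[L,\Lambda^\sigma]\Lambda^{-\sigma}$ only by an operator of order $-1$. Hence
\[
\|Pu'\|\leq C\|u'\|+C_N\big(\|Lu\|_\sigma+\|u'\|_{-1}\big).
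\]
Fix $N$ large enough to absorb the terms $C\|u'\|^2$. The lower order terms are then removed by $\|u\|_{\sigma-1/2}\leq\epsilon\|u\|_\sigma+C_\epsilon\|u\|_{-1}$.
\end{proof}

\subsection{Local estimates}
Suppose $f$ and $g=S_Af$ are smooth. Since $a\leq0$, the function $A(f-g)$ is orthogonal to the $L^2$ kernel of $\Lb$. Let $v$ be the solution of
\begin{equation}\label{eq:v}
Lv=A(f-g)
\end{equation}
of least $L^2$ norm, and set $w=\Psi v$. By (F1),
\begin{equation}\label{eq:low}
\|g\|_{a/2}+\|v\|\leq C\|f\|_{a/2}.
\end{equation}
For each $k$, $v$ differs from a solution in $H^k$ by the conjugate of a CR function. By (F2), that difference is smooth on $\Cp$. Thus $w$ is smooth.

The microsupport of $[L,\Psi]$ misses the characteristic set. So $[L,\Psi]=B_1L+R$, where $R$ is smoothing and $B_1$ has order $-1$ and microsupport off $\Char^+$. It follows that
\begin{equation}\label{eq:system}
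\Lb g=0,\qquad Ag+Lw=F,
\end{equation}
where $F=(\Psi+B_1)Af+(I-\Psi-B_1)Ag+Rv$. By (F2) and \eqref{eq:low}, $\|F\|_{s-a}\leq C_s\|f\|_s$ for all $s\geq a/2$.

\begin{lem}\label{lem:local}
Let $s\geq a/2$, and let $\chi_1,\chi_2$ be real cutoffs with $\chi_2=1$ near the support of $\chi_1$. Then
\begin{align}
\|\chi_1g\|_s&\leq C\big(\|f\|_s+\|\chi_2w\|_{s-a}+\|\chi_2g\|_{s-1/2}\big),\label{eq:g}\\
\|L(\chi_1w)\|_{s-a}&\leq C\big(\|f\|_s+\|\chi_2g\|_s+\|(L\chi_1)w\|_{s-a}\big).\label{eq:w}
\end{align}
If $\lambda>0$ on the support of $\chi_1$, then
\begin{equation}\label{eq:strict}
\|\chi_1g\|_s+\|\chi_1w\|_{s-a+1/2}\leq C\|f\|_s .
\end{equation}
\end{lem}

\begin{proof}
Estimate \eqref{eq:w} follows from \eqref{eq:system}, \eqref{eq:low}, and pseudolocality. For \eqref{eq:g}, pair the identity
\[
A\chi_1g=\chi_1F-\chi_1Lw+[A,\chi_1]g
\]
with $\Lambda^{2s-a}\chi_1g$, and apply G\aa rding's inequality on the left. Since $\Lb g=0$,
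\[
-(\chi_1Lw,\Lambda^{2s-a}\chi_1g)=(w,[\Lb,\chi_1\Lambda^{2s-a}\chi_1]g).
\]
The commutator has the form $\chi_2(E_1\chi_1+E_2\chi_2)$, where $E_1$ has order $2s-a$ and $E_2$ has order $2s-a-1$. So this term is at most $C\|\chi_2w\|_{s-a}(\|\chi_1g\|_s+\|\chi_2g\|_{s-1})$, and \eqref{eq:g} follows.

For $s=a/2$, \eqref{eq:strict} follows from \eqref{eq:low} and Lemma \ref{lem:weight} with $B=\Psi$. Suppose it holds at $s'$ for all such cutoffs, and let $s'\leq s\leq s'+\frac12$. Then \eqref{eq:g} bounds $\|\chi_1g\|_s$ for all such cutoffs. Next, \eqref{eq:w} and Lemma \ref{lem:weight}, with $B=\chi_1\Psi$, bound $\|\chi_1w\|_{s-a+1/2}$. Induction finishes the proof.
\end{proof}

The next lemma produces a Dirichlet condition on the edge of $\Sigma$.

\begin{lem}\label{lem:seq}
Let $s>0$ and $\sigma=s-a$. Let $f_k$ and $g_k=S_Af_k$ be smooth, with $\|f_k\|_s+\|\chi g_k\|_s\leq C$ and $\|f_k\|_{a/2}\to0$. Define $w_k$ as above, and set
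\[
W_k=\chi\bar eJ\Lambda^\sigma w_k .
\]
Then $W_k$, $XW_k$, $YW_k$, and $\sqrt\lambda\Lambda^{1/2}W_k$ are bounded in $L^2$. Furthermore, $W_k\to0$ in $L^2(U\setminus U_0)$, and there are $\epsilon_k\to0^+$ with
\begin{equation}\label{eq:hardy}
\int_{U_0}\frac{|W_k|^2}{d+\epsilon_k}\leq C .
\end{equation}
\end{lem}

\begin{proof}
The derivatives of $\chi$ are supported where $\lambda>0$. So \eqref{eq:w} and \eqref{eq:strict} bound $\|L(\chi w_k)\|_\sigma$, and Lemma \ref{lem:weight} gives the first assertion. By \eqref{eq:low}, $w_k\to0$ in $L^2$. Together with \eqref{eq:strict}, this gives $W_k\to0$ in $L^2_{loc}(U\setminus\Sigma)$.

Let $N_k(y)^2=\iint|W_k|^2dx\,dt$. Since $Y=\p_y+\alpha_2\p_t$, integration by parts in $t$ shows that $N_k'$ is bounded in $L^2(dy)$. Hence $|N_k(y)-N_k(y')|\leq C|y-y'|^{1/2}$. As $N_k\to0$ in $L^2_{loc}$ outside $[0,\ell]$, it tends to zero uniformly outside $(0,\ell)$. Therefore $N_k(y)^2\leq C(d+\epsilon_k)$ on $[0,\ell]$, for some $\epsilon_k\to0^+$.
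\end{proof}

\subsection{Proof of the basic estimate}
\begin{proof}[Proof of Proposition \ref{prop:basic}]
If the estimate fails, there are smooth $f_k$ and $g_k=S_Af_k$ with $\|f_k\|_s\to0$ and $\|\chi g_k\|_s=1$. Let $\sigma=s-a$, $\nu=s-a/2>0$, and $V_k=\chi\Lambda^sg_k$. Take $W_k$ from Lemma \ref{lem:seq}.

\emph{Step 1: equations in the variable $p$.}
By \eqref{eq:low} and \eqref{eq:strict}, $V_k$ and $W_k$ tend to zero weakly in $L^2$ and strongly in $L^2_{loc}(U\setminus\Sigma)$. By \eqref{eq:g}, $\|W_k\|$ stays bounded away from zero.

Both sequences also tend to zero microlocally off $\Char^+$. For $V_k$ this is (F2). For $W_k$ it follows from the microsupport of $\Psi$ and the bounds on $XW_k$ and $YW_k$. Consequently, any operator of order zero whose principal symbol vanishes on $\Gamma$ maps both sequences to sequences that tend to zero in $L^2$. In particular, both are concentrating.

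Apply $\chi\Lambda^s$ and $\chi\Lambda^\sigma$ to the two equations in \eqref{eq:system}. By \eqref{eq:comm},
\[
\big(\Lb_1+\tfrac12s\gamma\big)V_k\to0,\qquad\big(L_1+\tfrac12\sigma\gamma\big)W_k+\omega V_k\to0\qquad\text{in }L^2(U_0).
\]
Note that $\gamma(s-\frac12)=\nu\gamma+\delta$ and $\gamma(\sigma+\frac12)=\nu\gamma-\delta$. By Lemma \ref{lem:F}, the sequences
\begin{equation}\label{eq:p}
\begin{gathered}
\big(\tfrac12(\tilde X+i\p_y)+ibp^2+\tfrac12(\nu\gamma+\delta)\big)\F V_k,\\
\big(\tfrac12(\tilde X-i\p_y)+i\bar bp^2+\tfrac12(\nu\gamma-\delta)\big)\F W_k+\omega\F V_k
\end{gathered}
\end{equation}
are negligible. Denote by $e_k$ the vector formed from the six null sequences that occur.

On $\Cp$, the operators $\Lambda^{1/2}$ and $\langle D_t\rangle^{1/2}$ have the same principal symbol, and $\lambda\geq c_0t^2$ on $U_0$. So Lemmas \ref{lem:F} and \ref{lem:seq} bound $\|p\F W_k\|$. The mass of $W_k$ lies in $U_0$ up to $o(1)$. Hence there are $R$ and $c_1>0$ such that, for large $k$,
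\begin{equation}\label{eq:mass}
\int_{\Sigma\times[-R,R]}|\F W_k|^2\geq c_1 .
\end{equation}

\emph{Step 2: selection of a leaf.}
Let $\Pi=\R\times(0,\ell)$ and $\Pi_j=(2\pi j,2\pi j+2\pi)\times(0,\ell)$. For a function $u$ on $\Sigma\times\R_p$ and $q\in\R$, define a function on $\Pi$ by
\[
u^q(x,y)=e^{\gamma x/4}u(x,y,e^{\gamma x/2}q).
\]
Then $(\tilde Xu)^q=\p_xu^q$, and $\int_\R\int_{\Pi_j}|u^q|^2dx\,dy\,dq=\|u\|^2$ for every $j$.

For each $j$, the integral $\int_{-R}^R\int_{\Pi_j}|e_k^q|^2$ tends to zero. By dominated convergence, there are $\eta_j>0$ such that
\[
\beta_k=\frac1k+\sum_j\eta_j\int_{-R}^R\int_{\Pi_j}|e_k^q|^2\longrightarrow0 .
\]
Set
\[
\Theta_k(q)=\sum_j\frac1{1+j^2}\int_{\Pi_j}\Big(|(\F V_k)^q|^2+\frac{|(\F W_k)^q|^2}{d+\epsilon_k}\Big)
+\frac1{\beta_k}\sum_j\eta_j\int_{\Pi_j}|e_k^q|^2 .
\]
By \eqref{eq:hardy}, $\int_{-R}^R\Theta_k\,dq\leq C$. Comparing with \eqref{eq:mass}, we find $q_k\in[-R,R]$ for which
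\[
M_k=\|(\F W_k)^{q_k}\|_{L^2(\Pi_0)}>0\qquad\text{and}\qquad\Theta_k(q_k)\leq C'M_k^2 .
\]

\emph{Step 3: passage to the limit.}
Divide $(\F V_k)^{q_k}$, $(\F W_k)^{q_k}$, and $e_k^{q_k}$ by $M_k$. After passing to a subsequence, $q_k^2\to m\geq0$, and the first two sequences converge weakly on each $\Pi_j$ to functions $V$ and $W$. The third tends to zero in each $L^2(\Pi_j)$. The limits satisfy
\[
\int_{\Pi_j}\Big(|V|^2+\frac{|W|^2}d\Big)\leq C(1+j^2).
\]

We claim that $W\neq0$. By \eqref{eq:p}, $\p$ of the second sequence is precompact in $H^{-1}_{loc}(\Pi)$. By ellipticity, that sequence converges to $W$ strongly in $L^2_{loc}(\Pi)$. Its squared norm on $\Pi_0\cap\{d<\eta\}$ is at most $C'(\eta+\epsilon_k)$. Hence $\|W\|_{L^2(\Pi_0)}=1$.

Let $\D=\dbar+ime^{\gamma x}b$ and $E=e^{\nu\gamma x-i\delta y}$. The limits of \eqref{eq:p} are
\[
\D(EV)=0,\qquad\D^*(EW)=\omega EV .
\]
By Lemma \ref{lem:dir}, $u=EW$ is locally in $H^1$ up to the boundary of $\Pi$ and vanishes there. It satisfies the hypotheses of Lemma \ref{lem:liou}, so $u=0$. This is a contradiction.
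\end{proof}

\section{Irregularity Theorems for the Szeg\H o Projection and the Complex Green Operator}

\subsection{Proof of Theorem \ref{thm:A}}
Suppose $S_A$ preserves $C^\infty(M)$. By Lemma \ref{lem:res}, there are a resonance $\zeta$ and nonexceptional numbers $s_1,s_2$ with
\[
0<s_1<\frac{\Rre\zeta}\gamma+\frac a2<s_2 .
\]
Proposition \ref{prop:basic} now applies to every smooth $f$, at both $s_1$ and $s_2$. We will show that $H(\zeta)$ is onto. Since its index is zero, this is a contradiction.

Let $\kappa=(\zeta+\delta)/\gamma$, so that $s_1<\Rre\kappa+\frac12<s_2$. Choose $\psi$ with $\hat\psi\in C_c^\infty(0,\infty)$ and $\int\tau^\kappa\hat\psi\,d\tau=1$. Given a smooth $\varphi$ with compact support in the interior of $\Sigma$, set
\[
f_k=\chi\,\varphi(x,y)\,\psi(kt).
\]
Then $\|f_k\|_s\leq C_sk^{s-1/2}$ for every real $s$. Let $g_k,v_k,w_k$ be the associated functions. For $i=1,2$, Lemma \ref{lem:seq} applies to $k^{1/2-s_i}f_k$ with $s=s_i$. On $\Sigma\times(0,\infty)$, define
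\[
g^k(x,y,\tau)=k\,(\chi g_k)^\wedge(x,y,k\tau),\qquad
w^k(x,y,\tau)=k^{1-a}(\chi\bar eJw_k)^\wedge(x,y,k\tau).
\]
The functions $\tau^{s_i}g^k$ and $\tau^{s_i-a}w^k$ are bounded in $L^2$. Let $g$ and $w$ be weak limits along a subsequence. The function $W_k$ of Lemma \ref{lem:seq} differs by $o(1)$ in $L^2$ from the result of applying the multiplier $\max(\tau,0)^{s_i-a}$ to $k^{1/2-s_i}\chi\bar eJw_k$. Thus \eqref{eq:hardy} yields
\begin{equation}\label{eq:two}
\int_{\Sigma\times(0,\infty)}\Big(|\tau^{s_i}g|^2+\frac{|\tau^{s_i-a}w|^2}d\Big)<\infty,\qquad i=1,2 .
\end{equation}

To find the limiting equations, test $\Lb g_k=0$ and \eqref{eq:v} against functions $\chi\,\Phi(x,y,kt)$, where $\hat\Phi$ is smooth and compactly supported in the interior of $\Sigma\times(0,\infty)$. Up to $O(k^{-\infty})$, these wave packets are microlocalized at $\Gamma$. So $v_k$ may be replaced by $w_k$. On such packets, the operators $\Lb_1$, $L_1$, $JA$, and their adjoints act as
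\[
\dbar+\tfrac\gamma2t\p_t,\qquad\p+\tfrac\gamma2(t\p_t+1),\qquad\omega D_t^a,
\]
and their adjoints. The errors are $O(1/k)$ relative to the natural size of the packet in each Sobolev norm. The bounds at $s_1$, together with \eqref{eq:low}, show that these errors vanish in the limit. Therefore
\begin{equation}\label{eq:limit}
\big(\dbar-\tfrac\gamma2\p_\tau\tau\big)g=0,\qquad
\big(\p-\tfrac\gamma2\tau\p_\tau\big)w=\omega\tau^a(\varphi\hat\psi-g).
\end{equation}

By \eqref{eq:two}, the Mellin transforms
\[
g^\flat=\int_0^\infty\tau^\kappa g\,d\tau,\qquad w^\flat=\int_0^\infty\tau^{\kappa-a}w\,d\tau
\]
converge absolutely in $L^2(\Sigma)$, and $\int_\Sigma|w^\flat|^2/d<\infty$. Integrate \eqref{eq:limit} against $\tau^\kappa$ and $\tau^{\kappa-a}$, using cutoffs in $\log\tau$ to justify the integration by parts. Since $\gamma(\kappa-a+1)=\zeta-\delta$, we get
\[
\big(\dbar+\tfrac12(\zeta+\delta)\big)g^\flat=0,\qquad
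\big(\p+\tfrac12(\zeta-\delta)\big)w^\flat=\omega(\varphi-g^\flat).
\]
By Lemma \ref{lem:dir}, $u=e^{-i\delta y}w^\flat$ lies in $H^1_0(\Sigma)$. The two equations give
\[
H(\zeta)u=-\dbar_\zeta(e^{-i\delta y}\varphi).
\]

As $\varphi$ varies, the right sides are dense in $H^{-1}(\Sigma)$. Indeed, an element of $H_0^1(\Sigma)$ orthogonal to all of them is an exponential times an antiholomorphic function with zero boundary values, and so it vanishes. The range of $H(\zeta)$ is closed, so $H(\zeta)$ is onto. \qed

\subsection{Proof of Theorem \ref{thm:main}}
For (i), let $A$ be multiplication by the density of the given measure with respect to $d\mu$. Part (ii) follows from (i) and \eqref{eq:SG}.

For (iii), let $K$ be the Poisson operator of $\Omega$, and let $A=K^*(-r)^j\omega_0K$. This is a positive, elliptic, classical pseudodifferential operator of order $a=-1-j$. Moreover, $K$ identifies $H^{a/2}(M)$, with the inner product $(Au,v)$, with the harmonic functions in the weighted $L^2$ space \cite{BdM71,Eng08}. The weighted Bergman projection therefore maps $Kf$ to $KS_Af$. If it preserved $C^\infty(\bar\Omega)$, then $S_A$ would preserve $C^\infty(M)$, contrary to Theorem \ref{thm:A}. \qed

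\subsection{Proof of Corollary \ref{cor:worm}}\label{sec:cor}
A worm domain has the form
\[
\Omega=\big\{|z_1+e^{i\log|z_2|^2}|^2<1-\eta(\log|z_2|^2)\big\},
\]
where $\eta\geq0$ vanishes exactly on a compact interval $I$ of positive length. It is strictly pseudoconvex off the annulus $\Sigma=\{z_1=0,\ \log|z_2|^2\in I\}$ \cite{DiFo77a}.

Use the local holomorphic coordinates $x+iy$ and $\xi$ given by $z_2=e^{i(x+iy)}$ and $\xi=z_1e^{2(x+iy)}$. Where $\eta=0$, the boundary is
\[
2\Rre\xi+e^{-2x}|\xi|^2=0 .
\]
Its Levi form is a positive multiple of $|\xi|^2+O(|\xi|^3)$, so $\Sigma$ is nondegenerate. The function $t=e^{-2x}\Imm\xi$ is single valued, and $HM$ is the kernel of $dt+2t\,dx+O(t^2)$. The winding number is thus $\pm2$, and Theorem \ref{thm:main} applies.

Now let $n\geq3$. By \cite{DiFo77b}, the worm has a defining function $r$ for which $-\log(-r)$ is plurisubharmonic. Then
\[
\Omega_n=\{(z,z')\in\Omega\times\C^{n-2}:|z'|^2+r(z)<0\}
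\]
is smooth, bounded, and pseudoconvex. We use the Forelli--Rudin construction; see \cite{Lig89}. Under projection to $\Omega$, surface measure on $b\Omega_n$ pushes forward to
\[
c_n(-r)^{n-3}\big(|\nabla r|^2-4r\big)^{1/2}\,dV .
\]
The Szeg\H o projection of $\Omega_n$ commutes with unitary maps of $z'$. On functions of $z$ alone, it is therefore the Bergman projection of $\Omega$ for this weight. A smooth CR function on $b\Omega_n$ extends smoothly to $\bar\Omega_n$. By Theorem \ref{thm:main}(iii), the Szeg\H o projection of $\Omega_n$ is not globally regular. By \eqref{eq:SG}, neither are $G_0$ and $G_1$. \qed

\appendix
\section{Operators on the Annulus and the Strip}

\begin{lem}\label{lem:dir}
Suppose $u$, $\p u$, and $u/\sqrt d$ are square integrable on bounded subsets of $\Pi$. Then the extension of $u$ by zero lies in $H^1_{loc}(\R^2)$.
\end{lem}

\begin{proof}
Let $\theta_\eta(y)$ vanish for $d<\eta/2$, equal one for $d>\eta$, and satisfy $|\theta_\eta'|\leq C/\eta$. On bounded sets,
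\[
\int|\theta_\eta'u|\leq C\Big(\int_{d<\eta}|u|^2/d\Big)^{1/2}\longrightarrow0 .
\]
So $\p$ commutes with extension by zero, and ellipticity of $\p$ gives the result.
\end{proof}

\begin{lem}\label{lem:res}
For every smooth positive $\omega$, the operators $H(\zeta)$ are Fredholm of index zero. The real parts of the resonances form a closed discrete set that is unbounded above.
\end{lem}

\begin{proof}
The operator $H(0)$ is coercive, and $H(\zeta)-H(0)$ is compact. By the analytic Fredholm theorem, the resonances are discrete in $\C$. Since $H(\zeta+i)=e^{-ix}H(\zeta)e^{ix}$, their real parts form a closed discrete set.

The operator $\p_\zeta:H_0^1\to L^2$ has closed range. The orthogonal complement of this range consists of the functions $e^{-i\bar\zeta y}\phi'$, with $\phi'$ holomorphic and square integrable. The functions $e_n=e^{in(x+iy)}$, $n\in\mathbb Z$, span a dense set of such $\phi'$. Suppose a nonzero holomorphic $\phi\in L^2(\Sigma)$ satisfies
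\begin{equation}\label{eq:toep}
\int_\Sigma\omega\,e^{2i\zeta y}\phi\,\bar e_n=0\qquad\text{for all }n .
\end{equation}
Then $\omega e^{i\zeta y}\phi=\p_\zeta u$ for some nonzero $u\in H_0^1(\Sigma)$. Since $\dbar_\zeta(e^{i\zeta y}\phi)=0$, we have $H(\zeta)u=0$. So it suffices to solve \eqref{eq:toep} with $\Rre\zeta$ arbitrarily large.

Let $N_n=\max(1,e^{-n\ell})$, and look for $\phi=\sum\phi_me_m/N_m$ with $(\phi_m)\in\ell^2(\mathbb Z)$. Let $\omega_j(y)=\int_0^{2\pi}\omega e^{-ijx}dx$. For nonreal $2i\zeta$, \eqref{eq:toep} says that $(\phi_m)$ is in the kernel of the matrix
\[
Q_{nm}(\zeta)=\frac{2i\zeta-2n}{N_nN_m}\int_0^\ell\omega_{n-m}(y)e^{\varrho y}dy,\qquad\varrho=2i\zeta-m-n .
\]
Put $\zeta=\pi j/\ell+\zeta'$, with $\zeta'$ in a compact set and $j$ a large integer. Then $|\varrho|\geq j/\ell$, $|e^{\varrho y}|\leq CN_nN_m$, and $(2i\zeta-2n)/\varrho=1+(m-n)/\varrho$. Two integrations by parts give
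\[
Q_{nm}(\zeta)=\frac{e^{2i\zeta'\ell}\omega_{n-m}(\ell)e^{-(m+n)\ell}-\omega_{n-m}(0)}{N_nN_m}+O\big(j^{-1}\langle n-m\rangle^{-2}\big).
\]
Hence, in operator norm and locally uniformly in $\zeta'$,
\[
Q(\pi j/\ell+\zeta')\longrightarrow Q_\infty(\zeta')=e^{2i\zeta'\ell}B_\ell-B_0 .
\]
Here $B_0$ and $B_\ell$ represent the forms $\int_{y=0}\omega|\phi|^2dx$ and $\int_{y=\ell}\omega|\phi|^2dx$.

Both operators are nonnegative and injective, and $B=B_0+B_\ell$ is invertible. The restriction of $B_0$ to the indices $n<0$ is compact, and so is the restriction of $B_\ell$ to the indices $n\geq0$. Modulo compact operators, they therefore act on complementary blocks, and each is invertible on its own block. Thus every $Q_\infty(\zeta')$ is Fredholm. Its index is zero, since $Q_\infty(0)$ is self-adjoint.

Let $Z=B^{-1/2}B_0B^{-1/2}$. Then $0\leq Z\leq I$, and $Z(I-Z)$ is compact and injective. So $Z$ has an isolated eigenvalue $z_0\in(0,1)$. We have
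\[
Q_\infty(\zeta')=B^{1/2}\big(e^{2i\zeta'\ell}(I-Z)-Z\big)B^{1/2}.
\]
Choose $\zeta_0$ with $e^{2i\zeta_0\ell}=z_0/(1-z_0)$. Then $Q_\infty$ is not invertible at $\zeta_0$, but it is invertible on the boundary of a small disc centered there.

Suppose $Q(\pi j/\ell+\cdot)$ were invertible on the closed disc for infinitely many $j$. The maximum principle would bound the inverses at $\zeta_0$, and $Q_\infty(\zeta_0)$ would be invertible. So for all large $j$, the operator $Q$ is not invertible at some point near $\pi j/\ell+\zeta_0$. It is Fredholm of index zero there, and so it has a kernel.
\end{proof}

\begin{lem}\label{lem:liou}
Let $\nu>0$, $m\geq0$, and $\D=\dbar+ime^{\gamma x}b$. Assume there is no resonance with $\Rre\zeta=\nu\gamma$. Let $u$ be locally in $H^1$ up to the boundary of $\Pi$, with zero boundary values. If $\D\omega^{-1}\D^*u=0$ and
\[
\|u\|_{L^2(\Pi_j)}+\|\D^*u\|_{L^2(\Pi_j)}\leq C(1+|j|)e^{2\pi\nu\gamma j}\qquad\text{for all }j\in\mathbb Z,
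\]
then $u=0$.
\end{lem}

\begin{proof}
Suppose first that $m=0$. The Floquet transform in $x$ \cite{Kuc93} decomposes $H(\nu\gamma)$, acting on $\Pi$, into the operators $H(\nu\gamma+i\xi)$ on $\Sigma$, $0\leq\xi\leq1$. These are uniformly invertible, so
\[
\|\phi\|_{H^1(\Pi)}\leq C\|H(\nu\gamma)\phi\|_{H^{-1}(\Pi)}\qquad\text{for }\phi\in H^1_0(\Pi).
\]
The function $u'=e^{-\nu\gamma x}u$ solves $H(\nu\gamma)u'=0$. By ellipticity of $\p$, its $H^1(\Pi_j)$ norms grow at most linearly. Take $\phi=e^{-\epsilon\langle x\rangle}u'$. Then $\|H(\nu\gamma)\phi\|_{H^{-1}}\leq C\epsilon\|\phi\|_{H^1}$, and so $\phi=0$ when $\epsilon$ is small.

Now suppose $m>0$. By \eqref{eq:lam2}, $[\D,\D^*]=me^{\gamma x}\lambda_2$, and $\lambda_2\geq c_0>0$. Let $\varphi(x)$ be a real cutoff. Testing the equation against $\varphi^2u$ gives $\|\varphi\D^*u\|\leq C\|\varphi'u\|$. Consequently,
\begin{equation}\label{eq:cacc}
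c_0m\int_\Pi e^{\gamma x}\varphi^2|u|^2\leq\|\D^*(\varphi u)\|^2\leq C\int_\Pi|\varphi'|^2|u|^2 .
\end{equation}
In particular,
\[
\|u\|_{L^2(\Pi_j)}\leq Ce^{-\pi\gamma j}\|u\|_{L^2(\Pi_{j-1}\cup\Pi_j\cup\Pi_{j+1})}.
\]
After finitely many iterations, this shows that $u$ decays exponentially as $x\to+\infty$. Because $\nu\gamma>0$, it also decays exponentially as $x\to-\infty$. So $u\in L^2(\Pi)$. Letting $\varphi\to1$ in \eqref{eq:cacc}, with $\varphi'\to0$ uniformly, gives $u=0$.
\end{proof}

\end{document}
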